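\documentclass[a4paper,twoside]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[english]{babel}
\usepackage[unicode]{hyperref}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{nota}{Notation}
\newtheorem{rema}[subsection]{Remark}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\DeclareMathOperator{\Frac}{\mathsf{Frac}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Tr}{\mathsf{Tr}}
\DeclareMathOperator{\rk}{\mathsf{rk}}
\DeclareMathOperator{\ch}{\mathsf{ch}}
\DeclareMathOperator{\Coh}{\mathbf{Coh}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Q}{\mathsf{Q}}
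\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Rint}{\mathcal{R}^{\mathrm{int}}}
\newcommand{\Rbd}{\mathcal{R}^{\mathrm{bd}}}
\newcommand{\Ebar}{\overline{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cf}{\textit{cf.}\ }
\newcommand{\ie}{\textit{i.e.}\ }

\title[Frobenius modules over multivariable Robba rings]{Drinfeld's lemma and slope theory for Frobenius modules over multivariable Robba rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\R_\Delta$ be the Robba ring in finitely many variables over a finite extension of $\QQ_p$, with an arbitrary Frobenius lift in each variable. We study modules over $\R_\Delta$ with commuting partial Frobenius structures and nothing else: no connection, no group action, no integral lattice. We prove Drinfeld's lemma for them: every such module embeds in an external tensor product of Frobenius modules in one variable, and morphisms and extensions between external products satisfy the K\"unneth formula. We then prove Kedlaya's slope theorem in several variables for the lifts that fix no non-constant meromorphic function, a class that contains all lifts given by power series. Semistable modules satisfy a Bogomolov inequality, and a module is \'etale if and only if it is semistable of degree zero with vanishing second Chern number. Such modules correspond to overconvergent representations of a product of Galois groups.
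\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\QQ_p$ and $\Delta$ a finite set. The $p$-adic representations of $G_K^\Delta$ are classified by \'etale $(\varphi,\Gamma)$-modules in $\#\Delta$ variables, with one partial Frobenius for each variable (\cite{Z}, \cite{PZ}, \cite{CKZ}). Brinon, Chiarellotto and Mazzari \cite{BCM} developed their Sen theory and de Rham theory, with a multivariable version of Berger's work \cite{Be} in view, and Poyeton and Vanni \cite{PV} went on to crystalline and semistable periods. In one variable, Berger's theory takes place over the Robba ring and involves Frobenius modules that are not \'etale. Its foundation is Kedlaya's slope theorem (\cite{K04}, \cite{K08}), which concerns the Frobenius structure alone, and which therefore serves equally for $(\varphi,\Gamma)$-modules, $p$-adic differential equations and Kisin modules.

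In this article, we construct the corresponding theory over the multivariable Robba ring $\R_\Delta$ of \cite{PZ}. The first result is a form of Drinfeld's lemma \cite{Dr}. \emph{For arbitrary Frobenius lifts $(\varphi_\alpha)_{\alpha\in\Delta}$, every finite projective $\R_\Delta$-module with commuting partial Frobenius structures embeds in an external tensor product $\boxtimes_\alpha D_\alpha$ of Frobenius modules in one variable} (theorem \ref{theoDrinfeld}). Morphisms and extensions between such products are given by the K\"unneth formula (proposition \ref{propKunneth}).

The second result is the slope theorem. Here we assume that no $\varphi_\alpha$ fixes a non-constant meromorphic function. This holds for all lifts given by power series, among them the cyclotomic, Lubin--Tate and Kummer lifts. The literal analogue of Kedlaya's theorem is false, since a module can be semistable of degree zero for every polarization without being \'etale (remark \ref{remaexample}). We define a Chern character and show that its quadratic part is the only further obstruction. \emph{Semistable modules satisfy a Bogomolov inequality, and a module is \'etale if and only if it is semistable of degree zero and its second Chern number vanishes} (theorems \ref{theoBogomolov} and \ref{theoslope}). These statements are modeled on those of Bogomolov, Donaldson, Uhlenbeck--Yau and Simpson for complex projective varieties (\cite{Bo}, \cite{Do}, \cite{UY}, \cite{Si}).

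\medskip

The closest earlier results need an additional structure. Carter, Kedlaya and Z\'abr\'adi \cite{CKZ} treat modules that are already known to be \'etale. Kedlaya's multivariable local monodromy theorem \cite{Kmon}, and Drinfeld's lemma for $F$-isocrystals with its partial slope filtrations (\cite{KDL}, \cite{KX}), concern modules with an integrable connection. Without a connection, there is no given way to compare the restrictions of a module to two nearby fibres. We replace it by the fact that the morphisms between two varying fibres are governed by a coherent sheaf on the square of an annulus. The support of this sheaf contains the diagonal and is invariant under both partial Frobenius maps. If it is the whole square, one variable splits off at once. If it is a curve, we split off the variable by applying the K\"unneth formula along that curve.

Two limits should be pointed out. We do not know whether the slope theorem holds for lifts that do fix a non-constant meromorphic function, such as the one defined by the canonical subgroup (remark \ref{remaGH}). Also, we make no claim about perfect Robba rings, \ie about products of Fargues--Fontaine curves: our arguments use the finite-dimensionality of spaces of morphisms, which fails there.

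\medskip

The article is organized as follows. The second section fixes notations and recalls the theory in one variable. The third section studies families: we prove a finiteness statement for morphisms (proposition \ref{propQ}) and the K\"unneth formula, and we treat modules of rank one and invariant analytic subsets. The fourth section contains the proof of Drinfeld's lemma. In the fifth section we compute the Grothendieck group (proposition \ref{propK0}), prove the Bogomolov inequality and the slope theorem, and relate \'etale modules to representations of a product of Galois groups (corollary \ref{coroGalois}).

\section{Notations}

Let $E$ be a finite extension of $\QQ_p$, with ring of integers $\OO_E$, uniformizer $\varpi$ and residue field $k$. Normalize the valuation by $v(p)=1$. If $I\subset\left]0,\infty\right[$ is an interval with rational endpoints, $A(I)$ is the rigid annulus $v(x)\in I$ over $E$. The Robba ring is $\R=\bigcup_r\OO(A(]0,r]))$. Let $\Rint\subset\R$ be the discrete valuation ring of series with coefficients in $\OO_E$, and $\Rbd$ its fraction field, with Gauss valuation $w$. The ring $\R$ is a B\'ezout domain, and $\R^\times=(\Rbd)^\times$ (\cf \cite[\S1.1]{K08}).

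A \emph{Frobenius lift} is an $E$-linear substitution $\varphi$ with $\varphi(x)\in\Rint$ and $\varphi(x)\equiv x^q\bmod\varpi$, where $q>1$ is a power of $p$. The derivative $\varphi'$ of $\varphi(x)$ is a unit of $\R$, and $w(\varphi')>0$. If $r$ is small and $I\subset\left]0,r/q\right]$, then $\varphi$ defines a finite \'etale map $A(I)\to A(qI)$, and $1,x,\ldots,x^{q-1}$ is a basis of $\OO(A(I))$ over $\OO(A(qI))$; this follows by perturbation from the case $\varphi(x)=x^q$. The first coordinate in this basis is a continuous left inverse $\psi$ of $\varphi$.

\begin{lemm}\label{lemmcontract}
Let $\Phi$ be a square matrix over $\Rbd$ with $w(\Phi)>0$. A vector $u$ over $\R$ such that $u=\Phi\varphi(u)$ is zero.
\end{lemm}

\begin{proof}
Let $v_s$ be the Gauss valuation on the circle $v(x)=s$. There is $c>0$ such that $v_s(u)\geq c+v_{qs}(u)$ for all small $s$. Hence $v_{s/q^n}(u)\to+\infty$, which forces all coefficients of $u$ to vanish.
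\end{proof}

Let $\Delta$ be a finite set and $\delta=\#\Delta\geq1$. For each $\alpha\in\Delta$, fix a variable $x_\alpha$ and a Frobenius lift $\varphi_\alpha$, of degree $q_\alpha$. Fix $r\in\QQ_{>0}$ small enough for all of them. For $J\subset\Delta$, put $X_J=\prod_{\alpha\in J}A(]0,r])$. This space is smooth, geometrically connected and quasi-Stein. The multivariable Robba ring $\R_\Delta$ is the union of the rings $\OO(X_\Delta)$ as $r\to0$.

\begin{defi}
Let $S$ be a rigid space. A \emph{$\varphi_J$-sheaf} on $X_J\times S$ is a coherent sheaf $F$ with commuting isomorphisms $\varphi_\alpha^*F\simeq F$ for $\alpha\in J$, the one of index $\alpha$ being defined where $v(x_\alpha)\leq r/q_\alpha$. When $S$ is not mentioned, it is a point. A locally free $\varphi_J$-sheaf is called a \emph{$\varphi_J$-bundle}. An \emph{external product} is a $\varphi_\Delta$-bundle $\boxtimes_{\alpha\in\Delta}D_\alpha$, where $D_\alpha$ is a $\varphi_\alpha$-bundle.
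\end{defi}

A finite projective $\R_\Delta$-module $M$ with commuting isomorphisms $\varphi_\alpha^*M\simeq M$ defines a $\varphi_\Delta$-bundle for all small $r$, and morphisms of modules are morphisms of bundles for small $r$. It thus suffices to work with a fixed $r$.

\begin{nota}
(1) Morphisms, extensions, subsheaves and ideals of $\varphi_J$-sheaves are always compatible with the Frobenius structures. We put $\HH^0(F)=\Hom(\OO,F)$ and $\HH^1(F)=\Ext^1(\OO,F)$. A subset $Z$ is \emph{invariant} if $\varphi_\alpha^{-1}(Z)=Z$ on the domain of each $\varphi_\alpha$.

\noindent
(2) Points are classical points unless otherwise stated, and the fibre $F_b$ over a point $b\in S$ has coefficients in the residue field of $b$. To \emph{enlarge} $E$ is to replace it by a finite extension.

\noindent
(3) When an index $\alpha$ has been singled out, we put $A=X_{\{\alpha\}}$ and $B=X_{\Delta\setminus\{\alpha\}}$. The fibres $M_b$, for $b\in B$, are the \emph{$\alpha$-axes} of the $\varphi_\Delta$-sheaf $M$.

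\noindent
(4) Put $I_\alpha=[r/q_\alpha^2,r]$ and $I'_\alpha=[r/q_\alpha^2,r/q_\alpha]$. By gluing successive pull-backs, a $\varphi_\alpha$-sheaf on $A\times S$ amounts to a coherent sheaf $F$ on $A(I_\alpha)\times S$ with an isomorphism $\varphi_\alpha^*F\simeq F$ on $A(I'_\alpha)\times S$. Proceeding one variable at a time, we see that restriction of $\varphi_\Delta$-sheaves to the \emph{fundamental affinoid} $\prod_\alpha A(I_\alpha)$ is fully faithful.
\end{nota}

Assume for a moment that $\delta=1$. A $\varphi$-bundle $D$ gives a free module $D_\R$ over $\R$ (\cf \cite[\S2.8]{K05}). If $\Phi$ is its Frobenius matrix in some basis, we put $\deg D=-w(\det\Phi)$; the sign is opposite to that of \cite{K08}. By means of determinants, the degree extends additively to all $\varphi$-sheaves. The slope is $\deg/\rk$, and $D$ is \emph{semistable} if no subsheaf has a larger slope. We call $D$ \emph{stable} if, even after enlarging $E$, all non-zero proper subsheaves have a smaller slope. We call $D$ \emph{\'etale} if $\Phi$ can be chosen in $\GL_n(\Rint)$.

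\begin{prop}\label{propKedlaya}
\emph{(Kedlaya, \cf \cite[Proposition 1.2.6, \S1.4, Theorems 1.6.10 and 1.7.1]{K08})}
\begin{itemize}
\item[(i)] A non-zero torsion $\varphi$-sheaf has positive degree, and $\varphi$-bundles have Harder--Narasimhan filtrations. The semistable $\varphi$-bundles of a given slope form an abelian category, stable under extensions, in which objects have finite length and morphisms have constant rank.
\item[(ii)] A $\varphi$-bundle is \'etale if and only if it is semistable of degree $0$. In bases with Frobenius matrices in $\GL_n(\Rint)$, a morphism of \'etale bundles has its matrix over $\Rbd$.
\end{itemize}
\end{prop}

\begin{proof}
These results are proved over $\R$ in \emph{loc.\ cit.} To transfer them, we check that a saturated submodule of $D_\R$ extends to a subbundle of $D$ on $A(]0,r])$. It is given by a subbundle $N$ on some $A(]0,s])$. Put $s'=\min(qs,r)$, and consider $N\subset\varphi^*D$ on the finite \'etale cover $A(]0,s'/q])$ of $A(]0,s'])$. Its two pull-backs to the fibre square of this cover agree near $v(x)=0$. They agree everywhere, since each connected component of the fibre square surjects onto the annulus. So $N$ descends to a subbundle on $A(]0,s'])$, which extends $N$, and we iterate.
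\end{proof}

\section{Frobenius modules in families}

\subsection{Finiteness and the K\"unneth formula}

The following statement is an analogue of \cite[7.7.6]{EGA}. Its proof is a compactness argument in the manner of Cartan--Serre and Kiehl \cite{Ki}; such arguments were applied to $(\varphi,\Gamma)$-modules in \cite{KL}.

\begin{prop}\label{propQ}
Let $F$ be a $\varphi_J$-sheaf on $X_J\times S$. There are a coherent sheaf $\Q_J(F)$ on $S$ and a morphism $F\to\OO\boxtimes\Q_J(F)$ inducing a bijection
$$\Hom_{\OO_S}(\Q_J(F),T)\xrightarrow{\sim}\Hom(F,\OO\boxtimes T)$$
for every coherent sheaf $T$ on $S$. The formation of $\Q_J(F)$ commutes with every base change $S'\to S$. In particular, the dual of its fibre at $b$ is $\Hom(F_b,\OO)$.
\end{prop}

\begin{proof}
By compatibility with base change, $\Q_J(F)$ inherits any Frobenius structures that $F$ may have in the directions of $S$. By induction and gluing, we can thus assume that $J=\{\alpha\}$ and that $S$ is affinoid, with ring $\Lambda$. We drop the index $\alpha$.

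Choose generators $e_1,\ldots,e_m$ of $F$ on $A(I)\times S$, and a matrix $P$ of generating relations. On $A(I')\times S$, write $e_i=\sum_j\Phi_{ij}\varphi(e_j)$ and $\varphi(e_i)=\sum_j\Psi_{ij}e_j$. Put $V=\OO(A(I)\times S)^m$. Then $\Hom(F,\OO\boxtimes T)$ is the kernel on $V\otimes_\Lambda T$ of the $\Lambda$-linear map
$$\partial'\colon u\mapsto\big(u-\Phi\varphi(u),\ \varphi(u)-\Psi u,\ Pu\big).$$
Let $u_0,u_1,u_2$ be the restrictions of $u\in V$ to the circles $v(x)=r/q^2$, $r/q$, $r$. Write $g^+$ (resp.\ $g^-$) for the part of a Laurent series $g$ with exponents $\geq0$ (resp.\ $<0$). The operation $g\mapsto g^+$ on the first circle and the operation $g\mapsto g^-$ on the third one are continuous with values in $V$, and $u=u_0^++u_2^-$. Put
$$K(u)=\big(\Phi\varphi(u_1)\big)^++\big(\psi(\Psi u_1)\big)^-.$$
Then
$$u-K(u)=\big(u_0-\Phi\varphi(u_1)\big)^++\big(\psi(\varphi(u_2)-\Psi u_1)\big)^-,$$
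so that
\begin{equation}\label{eqparametrix}
1-K=\sigma\circ\partial'
\end{equation}
for a continuous $\Lambda$-linear map $\sigma$. The map $K$ factors through restriction to an interior circle, which is the limit in operator norm of its truncations. Hence $K=K_1+a'a$, where $\|K_1\|<1$, and $a\colon V\to\Lambda^n$ and $a'\colon\Lambda^n\to V$ are continuous and $\Lambda$-linear. Put $c=(1-K_1)^{-1}a'$.

By \eqref{eqparametrix}, an element $u\in V\otimes_\Lambda T$ killed by $\partial'$ satisfies $u=c(a(u))$. So $a$ identifies $\Hom(F,\OO\boxtimes T)$ with
$$\{t\in T^n\,;\ ac(t)=t,\ \partial'c(t)=0\}.$$
Expanding in Laurent series turns these conditions into a countable system of linear equations in $t$, with coefficients in $\Lambda$. The system does not depend on $T$, and the same system works after base change. We take for $\Q_J(F)$ the quotient of $\Lambda^n$ by the submodule generated by these equations.
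\end{proof}

In particular $\HH^0(\OO)$ is a finite-dimensional domain, so it is $E$, and $\Q_J(\OO)=\OO_S$. We will often use proposition \ref{propQ} in the following form. Let $M$ be a $\varphi_\Delta$-sheaf, $D$ a $\varphi_\alpha$-bundle, and $H$ the quotient of $\Q_\alpha(M\otimes D^\vee)$ by its torsion. The set of $b\in B$ such that $\Hom(M_b,D)\neq0$ is a closed analytic subset. It equals $B$ if and only if $H\neq0$, and the canonical morphism
\begin{equation}\label{eqcanonical}
M\to D\boxtimes H
\end{equation}
is then non-zero.

\begin{prop}\label{propKunneth}
For every external product, the natural maps
$$\bigotimes_{\alpha}\HH^0(D_\alpha)\to\HH^0(\boxtimes_\alpha D_\alpha)\quad\text{and}\quad\bigoplus_\alpha\Big(\HH^1(D_\alpha)\otimes\bigotimes_{\beta\neq\alpha}\HH^0(D_\beta)\Big)\to\HH^1(\boxtimes_\alpha D_\alpha)$$
are bijective. The tensor products are over $E$ and are not completed.
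\end{prop}

\begin{proof}
For a $\varphi_\alpha$-bundle $D$, let $C(D)$ be the complex $\partial=1-\varphi_\alpha\colon D(A(I_\alpha))\to D(A(I'_\alpha))$. Its cohomology groups are $\HH^0(D)$ and $\HH^1(D)$. Apply the previous proof to $F=D^\vee$ and $\Lambda=E$, taking a basis for $(e_i)$. Then $\partial'=(\partial,-\Psi\partial,0)$, and \eqref{eqparametrix} shows that $\partial$ is bounded below on $\Ker(a)$, which has finite codimension. So $\partial$ has finite-dimensional kernel and closed image. Since $E$ is discretely valued, closed subspaces of Banach spaces have closed complements. Thus $C(D)$ is continuously homotopy equivalent to $\HH^0(D)\oplus\HH^1(D)[-1]$.

It follows that the cohomology of $C=\widehat{\bigotimes}_\alpha C(D_\alpha)$ in degrees $0$ and $1$ is given by the sources of our two maps. On the other hand $H^0(C)=\HH^0(\boxtimes_\alpha D_\alpha)$. Given an extension of $\OO$ by $\boxtimes_\alpha D_\alpha$, lift $1$ to a section $e$ on the fundamental affinoid. The family $(e-\varphi_\alpha(e))_\alpha$ is a $1$-cocycle of $C$, and it is a coboundary if and only if the extension splits. This defines an injection $\HH^1(\boxtimes_\alpha D_\alpha)\to H^1(C)$, whose composite with the second map of the statement is the bijection just found.
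\end{proof}

\subsection{Line bundles and invariant subsets}

\begin{prop}\label{propline}
After enlarging $E$, every $\varphi_\Delta$-bundle $L$ of rank $1$ is an external product.
\end{prop}

\begin{proof}
Assume $\delta\geq2$ and single out $\alpha$. Let $\partial=1-\varphi_\alpha\colon\OO(A(I_\alpha))\to\OO(A(I'_\alpha))$, and let $\xi$ be a continuous linear form on the target that vanishes on the image. As $A(I_\alpha)\times B$ is quasi-Stein, $L$ admits there a connection $\nabla$ in the directions of $B$, not necessarily integrable. The difference $\varphi_\alpha^*\nabla-\nabla$ is a $1$-form on $B$ with coefficients in $\OO(A(I'_\alpha))$. Applying $\xi$ gives a $1$-form $\omega_\xi$ on $B$. It does not depend on $\nabla$, and its formation commutes with pull-back along maps to $B$. Therefore $\varphi_\beta^*\omega_\xi=\omega_\xi$ for $\beta\neq\alpha$. The coefficient $g$ of $\dd x_\beta$ then satisfies $g=\varphi_\beta'\,\varphi_\beta(g)$. Lemma \ref{lemmcontract}, applied on each $\beta$-axis, gives $g=0$. So $\omega_\xi=0$.

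Enlarge $E$ and choose a rational point $b_0\in B$. If $U$ is a small polydisc around $b_0$, then $L$ has a basis $e$ on $A(I_\alpha)\times U$. Write $\varphi_\alpha(e)=\lambda e$ and $\lambda_0=\lambda(\cdot,b_0)$. After shrinking $U$, the function $\ell=\log(\lambda/\lambda_0)$ is defined. Using the connection that kills $e$, we get $\dd(\xi(\ell))=-\omega_\xi=0$, whence $\xi(\ell)=0$ for every $\xi$. As $\partial$ has closed image and admits a continuous section on it, we have $\ell=g-\varphi_\alpha(g)$ for a function $g$ on $A(I_\alpha)\times U$ that vanishes over $b_0$. Shrink $U$ so that $\exp(g)$ is defined. In the basis $\exp(g)e$, Frobenius acts by $\lambda_0$. Thus $L\simeq L_{b_0}\boxtimes\OO_U$ over $U$.

Twisting, we can assume that $L_{b_0}=\OO$. The supports of $\Q_\alpha(L)$ and $\Q_\alpha(L^\vee)$ contain $U$, hence equal $B$. For each $b\in B$ there are thus non-zero morphisms $\OO\to L_b\to\OO$. Their composite is a non-zero constant, so $L_b\simeq\OO$. Consequently $\Q_\alpha(L)$ is a line bundle, and $L\to\OO\boxtimes\Q_\alpha(L)$ is an isomorphism. We conclude by induction on $\delta$.
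\end{proof}

\begin{lemm}\label{lemmprojection}
Let $Z\subset A\times B$ be an invariant closed analytic subset. Its projection to $B$ is an invariant closed analytic subset, which is different from $B$ if $\dim Z<\dim B$.
\end{lemm}

\begin{proof}
Invariance is clear. We can assume that $Z\neq A\times B$, and work over a connected affinoid $S\subset B$. Let $\mathcal{I}$ be the ideal of $Z$ on $A(I_\alpha)\times S$, and $\mathfrak{c}\subset\OO(S)$ the non-zero ideal generated by the Laurent coefficients of its sections. The zero set $V(\mathfrak{c})$ is the set of points over which $Z$ contains the whole fibre.

Assume first that $\mathfrak{c}=(1)$. Over a Berkovich point $z$ of $S$, the fibre of $Z\cap(A(I_\alpha)\times S)$ is finite. Choose a rational $s\in\left]r/q_\alpha,r\right[$ such that this fibre avoids the circles $v(x_\alpha)=s$ and $v(x_\alpha)=s/q_\alpha$. By compactness, $Z$ avoids them over an affinoid neighborhood $W$ of $z$. Then $Z\cap(A([s/q_\alpha,s])\times W)$ is affinoid and proper over $W$, hence finite over $W$. By invariance, it has the same image as $Z\cap(A\times W)$. This image is therefore closed analytic, of dimension at most $\dim Z$.

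In general, let $S'\to S$ be the blow-up of $\mathfrak{c}$. On $A(I_\alpha)\times S'$, the ideal generated by $\mathcal{I}$ is $\mathfrak{c}\mathcal{I}'$, where $\mathcal{I}'$ is compatible with $\varphi_\alpha$ and its Laurent coefficients generate the unit ideal. The preceding argument shows that the zero set of $\mathcal{I}'$ has closed analytic image in $S'$, hence also in $S$ by the proper mapping theorem \cite{Ki}. The projection of $Z$ is the union of this image and $V(\mathfrak{c})$. Outside $V(\mathfrak{c})$, it has dimension at most $\dim Z$.
\end{proof}

A torsion-free sheaf on a smooth space is locally free outside a closed subset of codimension at least $2$. So a torsion-free $\varphi_\Delta$-sheaf is locally free along $A\times\{b\}$ for all $b$ outside a proper invariant closed analytic subset of $B$.

\begin{coro}\label{corodivisor}
Every non-zero ideal $\mathcal{I}$ of the $\varphi_\Delta$-sheaf $\OO$ contains an invertible ideal.
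\end{coro}

\begin{proof}
This is clear if $\delta=1$. Otherwise, write the zero set of $\mathcal{I}$ as $Z_1\cup Z_2$, where $Z_1$ is the union of the components of codimension $1$ and $Z_2$ the union of the others. Both are invariant, and the ideal of $Z_1$ is invertible. By lemma \ref{lemmprojection} and induction on $\delta$, some invertible ideal pulled back from $B$ vanishes on $Z_2$. A power of the product of these two ideals is contained in $\mathcal{I}$ on the fundamental affinoid, hence everywhere.
\end{proof}

\section{Drinfeld's lemma for Frobenius modules}

\subsection{Splitting off one variable}

Call a non-zero torsion-free $\varphi_\Delta$-sheaf \emph{minimal} if it has no non-zero subsheaf of smaller rank, even after enlarging $E$. This property passes to the dual.

\begin{prop}\label{propsplit}
Assume $\delta\geq2$ and single out $\alpha$. Let $M$ be a reflexive minimal $\varphi_\Delta$-sheaf. After enlarging $E$, one of $M$ and $M^\vee$ embeds in $D\boxtimes H$, where $D$ is a $\varphi_\alpha$-bundle and $H$ is a torsion-free $\varphi_{\Delta\setminus\{\alpha\}}$-sheaf.
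\end{prop}

\begin{proof}
By minimality, it is enough to find a non-zero morphism. Denote by $p_1,p_2$ the two projections $A\times A\to A$, and also the maps $A\times A\times B\to A\times B$ that they induce. Put
$$Q=\Q_{\Delta\setminus\{\alpha\}}(p_1^*M\otimes p_2^*M^\vee).$$
This is a coherent sheaf on $A\times A$, with a Frobenius structure in each of the two variables.

Suppose that $Q$ has positive rank. Choose a rational point $y_0\in A$, and let $G$ be the restriction of $M^\vee$ to $\{y_0\}\times B$. The quotient $D$ of $Q|_{A\times\{y_0\}}$ by its torsion is a non-zero $\varphi_\alpha$-bundle. We get a non-zero pairing $M\otimes(\OO\boxtimes G)\to D\boxtimes\OO$, \ie a non-zero morphism $M\to D\boxtimes G^\vee$, and we are done. From now on, assume that $Q$ is torsion.

\medskip

\noindent
$\bullet$ \emph{An invariant curve.} Let $\Sigma_1$ be the reduced union of those one-dimensional components of the support of $Q$ on which neither $p_1$ nor $p_2$ is constant. It is invariant. It contains the diagonal, because of the pairing $M\otimes M^\vee\to\OO$. The maps $p_i\colon\Sigma_1\to A$ are flat, so over $\Sigma_1$ the sheaf $p_i^*M$ is reflexive with dual $p_i^*M^\vee$. By proposition \ref{propQ}, the morphisms $p_1^*M\to p_2^*M$ of $\varphi_{\Delta\setminus\{\alpha\}}$-sheaves over open subsets of $\Sigma_1$ form a coherent sheaf $\mathcal{H}$, namely the dual of $Q|_{\Sigma_1}$. It has positive rank on each component. Likewise, the morphisms $p_2^*M\to p_1^*M$ form a coherent sheaf $\mathcal{H}'$. Both have two Frobenius structures.

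The trace $\mathcal{E}nd(M)\to\OO$ is defined on all of $X_\Delta$, by normality. If $f$ and $g$ are local sections of $\mathcal{H}$ and $\mathcal{H}'$, then $\Tr(gf)$ is fixed by the $\varphi_\beta$ for $\beta\neq\alpha$, so it is a function on $\Sigma_1$. This gives a pairing
$$\tau\colon\mathcal{H}\otimes\mathcal{H}'\to\OO_{\Sigma_1}.$$
Let $\Sigma^\circ$ be the Zariski open set of smooth points of $\Sigma_1$ at which $\tau$ is perfect, and $\Sigma$ its Zariski closure. Both are invariant.

We claim that $\Sigma$ contains the diagonal. Let $\mathcal{E}$ be the coherent sheaf on $A$ of endomorphisms of $M$ as a $\varphi_{\Delta\setminus\{\alpha\}}$-sheaf. At general points of the diagonal, $\tau$ is the trace form of $\mathcal{E}$. Its kernel $\mathcal{N}$ is a two-sided ideal compatible with $\varphi_\alpha$, and all products of its sections have trace zero. So $\mathcal{N}$ spans a nilpotent algebra of endomorphisms of each fibre of $M$ at which $M$ is locally free. The $\varphi_\Delta$-subsheaf $\mathcal{N}M$ thus has smaller rank than $M$. By minimality it is zero. Hence $\mathcal{N}=0$, which proves the claim.

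By proposition \ref{propline} applied to $A\times A$, the ideal of $\Sigma$ is isomorphic to an external product $L_1\boxtimes L_2$, after enlarging $E$.

\medskip

\noindent
$\bullet$ \emph{A section along the curve.} On $\Sigma^\circ$, let $c=\sum_if_i\otimes g_i$, where $(f_i)$ and $(g_i)$ are local bases of $\mathcal{H}$ and $\mathcal{H}'$ that are dual under $\tau$. It is the preimage of the identity under the map $\mathcal{H}|_\Sigma\otimes\mathcal{H}'|_\Sigma\to\mathcal{E}nd(\mathcal{H}|_\Sigma)$. The kernel and cokernel of this map have invariant supports of dimension $0$. By lemma \ref{lemmprojection}, they are killed by $p_1^*\mathcal{J}_0$ for some non-zero ideal $\mathcal{J}_0$ of the $\varphi_\alpha$-sheaf $\OO_A$. With $\mathcal{J}=\mathcal{J}_0^2$, multiplication by $c$ thus extends to a morphism $p_1^*\mathcal{J}\to(\mathcal{H}\otimes\mathcal{H}')|_\Sigma$, compatible with both Frobenius structures.

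Choose a rational point $b_0\in B$ and a polydisc $U$ around it such that $M$ is locally free on $A\times U$. For $b\in U$, let $G_b$ be the $\varphi_\alpha$-bundle $M_b^\vee\otimes M_{b_0}$. Evaluate the $f_i$ at $b$ and the $g_i$ at $b_0$. Over a point $(y,y')\in\Sigma^\circ$, this gives an element of
$$\Hom(M_{(y,b)},M_{(y',b)})\otimes\Hom(M_{(y',b_0)},M_{(y,b_0)})=(G_b)_y\otimes(G_b^\vee)_{y'}.$$
In this way we obtain
$$c(b)\in\HH^0\Big(\big((G_b\otimes\mathcal{J}^{-1})\boxtimes G_b^\vee\big)\big|_\Sigma\Big).$$
Fix $(y,y')\in\Sigma^\circ$ with $y$ outside the zero set of $\mathcal{J}$. The value of $c(b_0)$ there is non-zero, because $\sum_i\Tr(g_if_i)$ is the rank of $\mathcal{H}$. This value depends analytically on $b$, so after shrinking $U$ we have $c(b)\neq0$ for all $b\in U$.

\medskip

\noindent
$\bullet$ \emph{Conclusion.} For $b\in U$, consider the exact sequence
$$0\to(G_b\otimes\mathcal{J}^{-1}\otimes L_1)\boxtimes(G_b^\vee\otimes L_2)\to(G_b\otimes\mathcal{J}^{-1})\boxtimes G_b^\vee\to\big((G_b\otimes\mathcal{J}^{-1})\boxtimes G_b^\vee\big)\big|_\Sigma\to0.$$
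If both factors of the first term have $\HH^0=0$, then this term has $\HH^1=0$ by proposition \ref{propKunneth}. In that case $c(b)$ lifts to the middle term, and the same proposition gives $\HH^0(G_b\otimes\mathcal{J}^{-1})\neq0$. So for every $b\in U$, one of the three spaces
$$\Hom(M_b,M_{b_0}\otimes\mathcal{J}^{-1}\otimes L_1),\qquad\Hom(M_b^\vee,M_{b_0}^\vee\otimes L_2),\qquad\Hom(M_b,M_{b_0}\otimes\mathcal{J}^{-1})$$
is non-zero. The three targets do not depend on $b$. The corresponding closed analytic subsets of $B$ cover $U$, so one of them is $B$. The canonical morphism \eqref{eqcanonical} for $M$ or for $M^\vee$ is then non-zero.
\end{proof}

\begin{theo}\label{theoDrinfeld}
Let $(\varphi_\alpha)_{\alpha\in\Delta}$ be arbitrary Frobenius lifts. Every torsion-free $\varphi_\Delta$-sheaf embeds in an external product. In particular, a finite projective $\R_\Delta$-module with commuting partial Frobenius structures embeds in $\boxtimes_\alpha D_\alpha$, where each $D_\alpha$ is a finite free $\varphi_\alpha$-module over $\R$.
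\end{theo}

\begin{proof}
We are free to enlarge $E$ to a finite extension $E'$. Indeed, the restriction of scalars of an external product over $E'$ is a direct summand of the external product over $E$ of the restrictions of scalars, because $E'$ is a direct factor of $E'\otimes_E\cdots\otimes_EE'$.

Let $\mathscr{P}$ be the class of torsion-free $\varphi_\Delta$-sheaves that embed in an external product. It is stable under subsheaves, and under direct sums, since a sum of external products is a summand of an external product. It is stable under twists by line bundles, by proposition \ref{propline}. We check three further properties.

\smallskip

\noindent
(a) \emph{If $M\subset M'$ are torsion-free of the same rank and $M\in\mathscr{P}$, then $M'\in\mathscr{P}$.} By corollary \ref{corodivisor}, some invertible ideal $L$ kills $M'/M$. Then $M'\subset L^{-1}\otimes M$.

\smallskip

\noindent
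(b) \emph{The class $\mathscr{P}$ is stable under duals and torsion-free quotients.} Let $M\subset P$ have rank $\rho\geq1$, where $P$ is an external product, and put $\det M=(\bigwedge^\rho M)^{\vee\vee}$. The quotient of $\bigwedge^{\rho-1}M$ by its torsion embeds in $P^{\otimes(\rho-1)}$. It is also a subsheaf of full rank of $M^\vee\otimes\det M$. So $M^\vee\in\mathscr{P}$ by (a). If $N$ is a torsion-free quotient of $M$, then $N^\vee\subset M^\vee$ and $N\subset N^{\vee\vee}$, so $N\in\mathscr{P}$.

\smallskip

\noindent
(c) \emph{The class $\mathscr{P}$ is stable under extensions.} Let $0\to M'\to M\to M''\to0$ be exact, with $M',M''\in\mathscr{P}$. Embed $M'$ in an external product $P'=\boxtimes_\alpha D'_\alpha$. Dualizing an embedding of $M''^\vee$, and twisting by an invertible ideal that kills $M''^{\vee\vee}/M''$, we find a morphism $P''=\boxtimes_\alpha D''_\alpha\to M''$ with torsion cokernel. Pull-back and push-out give an extension $N$ of $P''$ by $P'$. A subsheaf of $N$ maps to $M$ with torsion cokernel, so by (a) and (b) it suffices to show that $N\in\mathscr{P}$.

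By proposition \ref{propKunneth}, the class of $N$ is a finite sum of classes $\eta\otimes\bigotimes_{\beta\neq\alpha}f_\beta$. Here $\eta$ is the class of an extension $N_\alpha$ of $D''_\alpha$ by $D'_\alpha$, and $f_\beta\in\Hom(D''_\beta,D'_\beta)$. Such a class is represented by a push-out of $N_\alpha\boxtimes(\boxtimes_{\beta\neq\alpha}D''_\beta)$, hence by a quotient of the direct sum of this external product and $P'$. A Baer sum is a subquotient of a direct sum. So $N\in\mathscr{P}$ by (b).

\smallskip

We now argue by induction on $\delta$, the case $\delta=1$ being trivial. By (c) and induction on the rank, it suffices to treat a minimal $M$. We can replace it by $M^{\vee\vee}$. Proposition \ref{propsplit} and the induction hypothesis applied to $H$ show that $M$ or $M^\vee$ lies in $\mathscr{P}$. We conclude by (b).
\end{proof}

\section{Slope theory in several variables}

\subsection{First integrals}

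\begin{defi}
A \emph{first integral} of a Frobenius lift $\varphi$ is an element $f\in\Frac(\R)\setminus E$ such that $\varphi(f)=f$. The existence of one is unaffected by enlarging $E$.
\end{defi}

\begin{prop}\label{propintegral}
A Frobenius lift such that $\varphi(x)\in\OO_E[\![x]\!]$ has no first integral.
\end{prop}

\begin{proof}
Here $\varphi$ is a finite flat self-map of degree $q$ of the open unit disc. It contracts $\varpi\OO_E$, so after a translation we can assume $\varphi(0)=0$. Let $f$ be meromorphic on $A(]0,s])$ and satisfy $f\circ\varphi=f$ near $v(x)=0$. Put $s'=\min(qs,s+v(\varpi))$. Then $\varphi^{-1}(A(]0,s']))\subset A(]0,s])$, so $q^{-1}\Tr_\varphi(f)$ is a meromorphic extension of $f$ to $A(]0,s'])$. Iterating, we extend $f$ to the punctured disc, and $f\circ\varphi=f$ outside $\varphi^{-1}(0)$.

Suppose that $\varphi$ has a zero $a\neq0$. Taking the trace from a small neighborhood of $a$ shows that $f$ is meromorphic at $0$. Replacing $f$ by $1/f$ if necessary, we can assume it is regular there. As $\varphi^n(z)\to0$, we get $f(z)=f(0)$ for all $z$ near $0$.

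Otherwise $\varphi(x)$ is $x^q$ times a unit, so $v(\varphi(z))=qv(z)$ for all $z$. Let $z_0\neq0$ not be a pole of $f$. The function $f-f(z_0)=(f-f(z_0))\circ\varphi^n$ has at least $q^n$ zeros on the circle $v(z)=v(z_0)$, counted with multiplicities. As $n$ is arbitrary, $f$ is constant.
\end{proof}

\begin{rema}\label{remaGH}
Some lifts do have first integrals. Consider the deformation disc of a formal group of height $2$ over $\mathbf{F}_{p^2}$ whose Frobenius endomorphism is $p$. Near the boundary, division by the canonical subgroup of order $p^2$ is a Frobenius lift (\cf \cite[Chapter 3]{Ka}), and the period map $f$ of Gross and Hopkins \cite{GH} is a first integral. The equation $f(x_1)=f(x_2)$ then defines an invariant curve containing the diagonal, like the curve $\Sigma$ in the proof of proposition \ref{propsplit}. This example is not used below.
\end{rema}

\emph{In the rest of the article, we assume that none of the $\varphi_\alpha$ has a first integral.} By the usual argument for difference fields, the invariant meromorphic sections of a $\varphi_\alpha$-bundle $D$ then form an $E$-vector space of dimension at most $\rk D$.

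\begin{nota}
Let $\Coh_J$ be the inductive limit of the categories of $\varphi_J$-sheaves over the finite extensions of $E$ in an algebraic closure $\Ebar$. Let $\mathscr{T}_J$ be its quotient by the Serre subcategory of torsion sheaves.

If $c\in\Ebar$ and $r/q_\alpha<v(c)\leq r$, the \emph{orbit} of $c$ is the disjoint union $o=\bigsqcup_{n\geq0}\varphi_\alpha^{-n}(c)$. We denote its structure sheaf by $\OO_o$, and call the subset $\{x_\alpha\in o\}$ of $X_\Delta$ a \emph{wall}. Restriction to $x_\alpha=c$ identifies the objects of $\Coh_\Delta$ killed by the ideal of this wall with those of $\Coh_{\Delta\setminus\{\alpha\}}$. The inverse functor is $T\mapsto\OO_o\boxtimes T$.
\end{nota}

\begin{lemm}\label{lemmwalls}
Every non-zero ideal of $\OO$ in $\Coh_\Delta$ contains a finite product of ideals of walls. In particular, a proper invariant closed analytic subset of $X_\Delta$ lies in a finite union of walls.
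\end{lemm}

\begin{proof}
By corollary \ref{corodivisor} and proposition \ref{propline}, the ideal contains the image of a non-zero morphism $\boxtimes_\alpha L_\alpha\to\OO$, with $L_\alpha$ of rank $1$. The spaces $\Hom(L_\alpha,\OO)$ have dimension at most $1$. By proposition \ref{propKunneth}, the morphism is thus an external product of morphisms $L_\alpha\to\OO$. Finally, a non-zero ideal in one variable is a finite product of ideals of orbits.
\end{proof}

\subsection{The Chern character}

\begin{lemm}\label{lemmDeligne}
Let $(\mathscr{A}_\alpha)_{\alpha\in\Delta}$ be abelian categories, linear over a field of characteristic $0$, with objects of finite length and finite-dimensional spaces of morphisms. Let $\boxtimes\colon\prod_\alpha\mathscr{A}_\alpha\to\mathscr{A}$ be a multilinear functor to a linear abelian category, exact in each variable, such that
$$\bigotimes_\alpha\Hom(D_\alpha,D'_\alpha)\xrightarrow{\sim}\Hom(\boxtimes_\alpha D_\alpha,\boxtimes_\alpha D'_\alpha).$$
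Assume that every object of $\mathscr{A}$ is a subobject of some $\boxtimes_\alpha D_\alpha$, or that every object is a quotient of one. Then $\mathscr{A}$ is the tensor product of the $\mathscr{A}_\alpha$ in the sense of Deligne.
\end{lemm}

\begin{proof}
By \cite[\S5]{De}, the tensor product exists, satisfies the same formula for morphisms, and maps to $\mathscr{A}$ by an exact functor. It is a union of categories of modules over tensor products of finite-dimensional algebras. So each of its objects is both a kernel and a cokernel of a morphism between objects of the form $\boxtimes_\alpha D_\alpha$. This gives full faithfulness. The last assumption, used twice, gives essential surjectivity.
\end{proof}

\begin{coro}\label{corogeneric}
The category $\mathscr{T}_\Delta$ is the tensor product over $\Ebar$ of the categories $\mathscr{T}_{\{\alpha\}}$. Its simple objects are thus the products $\boxtimes_\alpha S_\alpha$ of simple objects; the $S_\alpha$ are unique up to isomorphism, and the endomorphism ring is $\Ebar$.
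\end{coro}

\begin{proof}
By lemma \ref{lemmwalls}, the space of morphisms in $\mathscr{T}_\Delta$ between two bundles $M$ and $N$ is $\varinjlim\Hom(L\otimes M,N)$, where $L$ runs over the external products of non-zero ideals. So the assumptions of lemma \ref{lemmDeligne} follow from proposition \ref{propKunneth} and theorem \ref{theoDrinfeld}.
\end{proof}

\begin{prop}\label{propK0}
The external tensor product induces an isomorphism
$$\bigotimes_{\alpha\in\Delta}K_0(\Coh_{\{\alpha\}})\xrightarrow{\sim}K_0(\Coh_\Delta).$$
\end{prop}

\begin{proof}
Call \emph{stratum} a product $\prod_{\alpha\in J}o_\alpha\times X_{\Delta\setminus J}$, where the $o_\alpha$ are orbits. By lemma \ref{lemmwalls} and induction, the support of any object is a finite union of strata. Every object thus has a finite filtration with each quotient killed by the ideal of a stratum. Let $\mathscr{C}_n\subset\Coh_\Delta$ be the subcategory of objects with support of dimension at most $n$. By corollary \ref{corogeneric}, the objects of $\mathscr{C}_n/\mathscr{C}_{n-1}$ have finite length, and the simple ones are the products
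$$(\boxtimes_{\alpha\in J}\OO_{o_\alpha})\boxtimes(\boxtimes_{\alpha\notin J}S_\alpha),\qquad\#J=\delta-n,$$
where $S_\alpha$ runs over a set of bundles representing the simple objects of $\mathscr{T}_{\{\alpha\}}$. They are pairwise non-isomorphic, with endomorphism ring $\Ebar$.

By Quillen's d\'evissage theorem \cite[\S5]{Qu}, the group $K_1(\mathscr{C}_n/\mathscr{C}_{n-1})$ is generated by the scalar automorphisms of these objects. They lift to $\mathscr{C}_n$. Hence the localization sequence of \emph{loc.\ cit.}\ gives an exact sequence
$$0\to K_0(\mathscr{C}_{n-1})\to K_0(\mathscr{C}_n)\to K_0(\mathscr{C}_n/\mathscr{C}_{n-1})\to0.$$
So the products above, for all $n$, form a basis of $K_0(\Coh_\Delta)$. We conclude by comparing with the case of one variable.
\end{proof}

\begin{defi}
The \emph{Chern character} is the additive map $\ch\colon K_0(\Coh_\Delta)\to\QQ[h_\alpha]_{\alpha\in\Delta}/(h_\alpha^2)_{\alpha\in\Delta}$ such that
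$$\ch(\boxtimes_\alpha F_\alpha)=\prod_{\alpha\in\Delta}\big(\rk F_\alpha+\deg(F_\alpha)h_\alpha\big).$$
Its constant term is the rank. We denote by $\deg_\alpha$ the coefficient of $h_\alpha$, and by $\ch_{\alpha\beta}$ that of $h_\alpha h_\beta$ for $\alpha\neq\beta$.
\end{defi}

\begin{rema}\label{remarestrict}
Derived restriction to a slice $x_\gamma=c$ acts on the Chern character by setting $h_\gamma=0$, as one sees on products $\boxtimes_\alpha F_\alpha$. It agrees with ordinary restriction for bundles. For any given sheaf, it does so for $c$ outside finitely many orbits, since there are finitely many associated primes on the fundamental affinoid. Therefore:
\begin{itemize}
\item[(1)] for a bundle, $\deg_\alpha$ can be computed on any $\alpha$-axis, and $\ch_{\alpha\beta}$ on any \emph{$(\alpha,\beta)$-plane}, \ie after fixing all the other variables;
\item[(2)] for any sheaf, $\rk$ and $\deg_\alpha$ are the rank and degree of a general $\alpha$-axis, and a given exact sequence stays exact on a general axis.
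\end{itemize}
Here \emph{general} means that the coordinates are chosen one after the other, each outside finitely many orbits. Note also that $\ch$ does not change when $r$ is decreased.
\end{rema}

\subsection{The Bogomolov inequality}

In the next three statements, $\delta\geq2$ and an index $\alpha$ is singled out.

\begin{prop}\label{propconstant}
Let $M$ be a torsion-free $\varphi_\Delta$-sheaf. After enlarging $E$, there are a polydisc $U\subset B$ and a $\varphi_\alpha$-bundle $D$ such that $M|_{A\times U}\simeq D\boxtimes\OO_U$ as $\varphi_\alpha$-sheaves.
\end{prop}

\begin{proof}
Let $p_1,p_2\colon A\times B\times B\to A\times B$ be the projections. The sheaf $Q=\Q_\alpha(p_1^*M\otimes p_2^*M^\vee)$ on $B\times B$ has a Frobenius structure in each of its $2\delta-2$ variables. By lemma \ref{lemmwalls}, it is locally free outside finitely many walls. So there is a point $b_0\in B$, which we can assume rational, such that $Q$ is locally free at $(b_0,b_0)$ and $M$ is locally free along $A\times\{b_0\}$. Put $D=M_{b_0}$.

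The identity of $D$ is a linear form on the fibre at $b_0$ of $Q|_{B\times\{b_0\}}=\Q_\alpha(M\otimes D^\vee)$. This sheaf is locally free near $b_0$, so the form extends to a polydisc $U$. We get a morphism $M|_{A\times U}\to D\boxtimes\OO_U$ that is the identity over $b_0$. After shrinking $U$, it is an isomorphism on $A(I_\alpha)\times U$, hence on $A\times U$.
\end{proof}

The next argument compares a sheaf with its modifications along special fibres, as in Langton's work \cite{La}.

\begin{prop}\label{propfiltration}
Let $M$ be a non-zero torsion-free $\varphi_\Delta$-sheaf. After enlarging $E$, there are a filtration $M=M^0\supset M^1\supset\cdots\supset M^m=0$ and exact sequences
$$0\to M^{i+1}\to M^i\to S_i\boxtimes H_i\to T_i\to0\qquad(0\leq i<m)$$
with the following properties, where $N_i=M^i/M^{i+1}$.
\begin{itemize}
\item[(i)] The $S_i$ are stable $\varphi_\alpha$-bundles, with slopes $\lambda_0\leq\lambda_1\leq\cdots$, and the $H_i$ are non-zero and torsion-free. Some $\alpha$-axis of $M$ is an iterated extension of copies of the $S_i$.
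\item[(ii)] For all $b\in B$, we have $\Hom(M^i_b,S_i)\neq0$ and $\Hom((T_i)_b,S_i)=0$.
\item[(iii)] We have $\deg_\alpha N_i=\lambda_i\rk N_i$, and $\ch_{\alpha\beta}(N_i)\leq\lambda_i\deg_\beta N_i$ for all $\beta\neq\alpha$. If $\delta=2$, equality holds if and only if $T_i=0$.
\end{itemize}
\end{prop}

\begin{proof}
Take $D$ and $U$ as in proposition \ref{propconstant}. After enlarging $E$, let $S$ be a stable quotient of $D$ whose slope $\lambda$ is the smallest Harder--Narasimhan slope of $D$. Its endomorphisms are scalars. Let $M\to S\boxtimes H$ be the canonical morphism \eqref{eqcanonical}, with kernel $M^1$ and cokernel $T$. Over $U$, it is the constant extension of $D\to S\otimes\Hom(D,S)^\vee$. The image of this last map is semistable of slope $\lambda$, hence of the form $S\otimes W$, and $W$ is the whole space by construction. So $T$ vanishes over $U$, and $M^1$ is of the form $D^1\boxtimes\OO_U$ over $U$, where all slopes of $D^1$ are at least $\lambda$. We repeat the construction with $M^1$, and so on. This gives (i) and the first half of (ii). It remains to treat one step, so we drop the index $i$.

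A morphism $T_b\to S$ is a linear form on $H_b$ whose associated morphism $M_b\to S$ is zero. As $H_b$ is a quotient of $\Hom(M_b,S)^\vee$, this form is zero. This proves (ii).

For a sheaf $F$, put $e_\beta(F)=\ch_{\alpha\beta}(F)-\lambda\deg_\beta F$. Then $e_\beta(S\boxtimes H)=0$, so $e_\beta(N)=-e_\beta(T)$. By lemmas \ref{lemmprojection} and \ref{lemmwalls}, $T$ is killed by a product $\mathcal{I}_1\cdots\mathcal{I}_n$ of ideals of walls $\{x_\gamma\in o\}$ with $\gamma\neq\alpha$. Filter $T$ by the $\mathcal{I}_1\cdots\mathcal{I}_jT$. Each quotient has the form $\OO_o\boxtimes T'$, where all $\alpha$-axes of $T'$ are quotients of powers of $S$. Its Chern character is $\deg(\OO_o)h_\gamma\ch(T')$. In particular $\rk T=\deg_\alpha T=0$, which gives $\deg_\alpha N=\lambda\rk N$. Moreover $e_\beta(\OO_o\boxtimes T')$ is zero if $\gamma\neq\beta$, and is
$$\deg(\OO_o)\,(\deg_\alpha T'-\lambda\rk T')$$
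if $\gamma=\beta$. This is non-negative, by remark \ref{remarestrict} and the semistability of powers of $S$. Hence $e_\beta(T)\geq0$.

Assume $\delta=2$ and $T\neq0$. Order the ideals so that $T\neq\mathcal{I}_1T$. For the first quotient, $T'$ is a non-zero fibre $T_b$. If we had $\deg T'=\lambda\rk T'$, then $T'$ would be a power of $S$, contradicting (ii). So $e_\beta(T)>0$.
\end{proof}

\begin{coro}\label{coroplane}
Let $\Delta=\{\alpha,\beta\}$, and let $M$ be a $\varphi_\Delta$-bundle with at least one \'etale $\alpha$-axis. Then $\ch_{\alpha\beta}(M)\leq0$, with equality if and only if all $\alpha$-axes of $M$ are \'etale.
\end{coro}

\begin{proof}
Apply proposition \ref{propfiltration}. The \'etale axis has a non-zero morphism to $S_0$, so $\lambda_0\geq0$. As $\sum_i\lambda_i\rk N_i=\deg_\alpha M=0$, all $\lambda_i$ vanish. Hence $\ch_{\alpha\beta}(M)\leq0$, with equality if and only if all $T_i$ vanish.

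The $H_i$ are bundles, since $B$ is a curve. If all $T_i$ vanish, every $\alpha$-axis is therefore an iterated extension of the $S_i$, and is \'etale. Conversely, assume that all $\alpha$-axes are \'etale. Each $(T_0)_b$ is the cokernel of a morphism from an \'etale bundle to a power of $S_0$. It is thus a power of $S_0$, hence zero by (ii). So $T_0=0$, and $M^1$ is a bundle with \'etale $\alpha$-axes. Continuing, we see that all $T_i$ vanish.
\end{proof}

\begin{defi}
Fix a \emph{polarization}, \ie positive real numbers $(a_\alpha)_{\alpha\in\Delta}$. The \emph{degree} and the \emph{second Chern number} of a $\varphi_\Delta$-sheaf $M$ are
$$\deg M=\sum_\alpha a_\alpha\deg_\alpha M\qquad\text{and}\qquad\ch_2(M)=\tfrac12\sum_{\alpha\neq\beta}a_\alpha a_\beta\ch_{\alpha\beta}(M).$$
A torsion-free $M$ is \emph{semistable} if no non-zero subsheaf has a larger slope $\deg/\rk$.
\end{defi}

Torsion-free sheaves have Harder--Narasimhan filtrations. Indeed, torsion sheaves have non-negative degree by remark \ref{remarestrict}. For $N\subset M$, the number $\deg_\alpha N$ is bounded above, as one sees by embedding $M$ in an external product and restricting to a general axis. It lies in a fixed discrete subgroup of $\QQ$, being the degree of the line bundle $\det N$ on one fixed axis. So the slopes of subsheaves attain a maximum, and the usual argument applies. By uniqueness and Galois descent, semistability is preserved when $E$ is enlarged.

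\begin{theo}\label{theoBogomolov}
Let $M$ be a semistable torsion-free $\varphi_\Delta$-sheaf. For every $\alpha\in\Delta$, we have
$$\sum_{\beta\neq\alpha}a_\beta\big(\deg_\alpha(M)\deg_\beta(M)-\rk(M)\ch_{\alpha\beta}(M)\big)\geq0.$$
If $\deg M=0$, then $\ch_2(M)\leq0$.
\end{theo}

\begin{proof}
We can assume $\delta\geq2$ and $M\neq0$. Let $\mu$ be the slope of $M$, and apply proposition \ref{propfiltration}. By partial summation and semistability,
$$\sum_i\lambda_i\deg N_i=\lambda_0\deg M+\sum_{i\geq1}(\lambda_i-\lambda_{i-1})\deg M^i\leq\mu\sum_i\lambda_i\rk N_i=\mu\deg_\alpha M.$$
Expanding $\deg N_i$ and using property (iii), we obtain
\begin{equation}\label{eqBogomolov}
a_\alpha\sum_i\lambda_i^2\rk N_i+\sum_{\beta\neq\alpha}a_\beta\ch_{\alpha\beta}(M)\leq\mu\deg_\alpha M.
\end{equation}
The Cauchy--Schwarz inequality gives $\sum_i\lambda_i^2\rk N_i\geq(\deg_\alpha M)^2/\rk M$, whence the first assertion. For the second one, multiply \eqref{eqBogomolov} by $a_\alpha$ and sum over $\alpha$.
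\end{proof}

\subsection{The slope theorem}

Let $\OO_\Delta^\dagger$ be the overconvergent ring of \cite{PZ} and \cite{CKZ}. It consists of the series $f=\sum_{n\in\ZZ^\Delta}c_nx^n$ with $c_n\in\OO_E$ for which there are $s,C>0$ such that
\begin{equation}\label{eqdagger}
v(c_n)+sn_\alpha\geq-C\qquad\text{for all }n\in\ZZ^\Delta\text{ and }\alpha\in\Delta.
\end{equation}
It is a subring of $\R_\Delta$, stable under the $\varphi_\alpha$, and it contains the ring $\Rint$ in each variable.

\begin{defi}
A $\varphi_\Delta$-bundle is \emph{\'etale} if, after decreasing $r$, it comes from a finitely presented $\OO_\Delta^\dagger$-module $M_0$ with commuting isomorphisms $\varphi_\alpha^*M_0\simeq M_0$. For $\delta=1$, this is the previous definition.
\end{defi}

\begin{theo}\label{theoslope}
Assume that no $\varphi_\alpha$ has a first integral, for instance that $\varphi_\alpha(x_\alpha)\in\OO_E[\![x_\alpha]\!]$ for all $\alpha$. Let $M$ be a $\varphi_\Delta$-bundle, and fix any polarization. The following are equivalent:
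\begin{itemize}
\item[(i)] $M$ is \'etale;
\item[(ii)] $M$ is semistable, $\deg M=0$ and $\ch_2(M)=0$;
\item[(iii)] for all $\alpha\in\Delta$, all $\alpha$-axes of $M$ are \'etale;
\item[(iv)] $M$ is the cokernel of a morphism between external products of \'etale bundles.
\end{itemize}
\end{theo}

\begin{proof}
For $\delta=1$, this is proposition \ref{propKedlaya}. Assume $\delta\geq2$ and $M\neq0$.

\smallskip

\noindent
$\bullet$ (ii)$\Rightarrow$(iii). Multiply \eqref{eqBogomolov} by $a_\alpha$ and sum over $\alpha$. As $\mu=0$ and $\ch_2(M)=0$, we find that for each $\alpha$, all the slopes $\lambda_i$ vanish. By proposition \ref{propfiltration}, $M$ then has an \'etale $\alpha$-axis for each $\alpha$, and $\ch_{\alpha\beta}(M)\leq0$ for all $\alpha\neq\beta$. Since $\ch_2(M)=0$, all the $\ch_{\alpha\beta}(M)$ vanish. By remark \ref{remarestrict} and corollary \ref{coroplane}, if an $(\alpha,\beta)$-plane contains one \'etale $\alpha$-axis, all its $\alpha$-axes are \'etale. Changing one coordinate at a time, we reach every $\alpha$-axis.

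\smallskip

\noindent
$\bullet$ (iii)$\Rightarrow$(ii). Restriction to general axes gives $\deg_\alpha M=0$, and $\deg_\alpha N\leq0$ for all $N\subset M$. Corollary \ref{coroplane} gives $\ch_{\alpha\beta}(M)=0$.

\smallskip

\noindent
$\bullet$ (iii)$\Rightarrow$(iv). A morphism between bundles satisfying (iii) has constant rank along each axis, hence constant rank. Its kernel and cokernel are therefore bundles satisfying (iii). Condition (iii) also passes to duals. So it is enough to embed $M$ in an external product of \'etale bundles. As in the proof of theorem \ref{theoDrinfeld}, we may enlarge $E$.

Single out $\alpha$, take $D$ and $U$ as in proposition \ref{propconstant}, and fix a rational point $y\in A$. The bundle $D$ is \'etale. The functor ``fibre at $y$'' is exact on \'etale bundles. Hence $D\otimes_ED_y^\vee$ has a largest \'etale subbundle whose fibre at $y$ is killed by the evaluation $D_y\otimes D_y^\vee\to E$. Let $D'$ be the quotient, and $\varepsilon\colon D'_y\to E$ the induced form. By Galois descent, this construction commutes with enlarging $E$. For every \'etale $N$, the map
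$$\Hom(N,D')\to N_y^\vee,\qquad f\mapsto\varepsilon\circ f_y$$
is injective, because the image of $f$ is \'etale. It is bijective for $N=D$, since $\xi\in D_y^\vee$ comes from the morphism $d\mapsto d\otimes\xi$.

Put $H=\Q_\alpha(M\otimes D'^\vee)$, let $\iota\colon M\to D'\boxtimes H$ be the universal morphism, and let $M_y$ be the restriction of $M$ to $\{y\}\times B$. Consider the composite
$$M_y\xrightarrow{\iota}D'_y\otimes H\xrightarrow{\varepsilon}H.$$
The transpose of its fibre at $b$ is the map above for $N=M_b$. So the composite is surjective, and it is bijective on the fibres at points of $U$. As $M_y$ is a bundle, it is an isomorphism. It follows that $H$ and $D'\boxtimes H$ satisfy (iii). Hence $\iota$ has constant rank, and it is injective because it is so on the fibres at points of $\{y\}\times B$. By induction on $\delta$, the bundle $H$ embeds in an external product of \'etale bundles, and so does $M$.

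\smallskip

\noindent
$\bullet$ (iv)$\Rightarrow$(i). In each factor of the two external products, choose a basis with Frobenius matrix invertible over $\Rint$. By propositions \ref{propKunneth} and \ref{propKedlaya}, the morphism has its matrix over $\OO_\Delta^\dagger$ after multiplication by a power of $p$. We take for $M_0$ the cokernel of this matrix.

\smallskip

\noindent
$\bullet$ (i)$\Rightarrow$(iii). For $b\in B$, put $\eta(b)=\sum_{\beta\neq\alpha}v(b_\beta)$. Replacing $b$ by a preimage under $\prod_{\beta\neq\alpha}\varphi_\beta$ changes $M_b$ only by an extension of scalars, and divides $\eta(b)$ by at least $p$. So $\eta=\eta(b)$ can be taken arbitrarily small. If $f$ satisfies \eqref{eqdagger} and $\eta<s$, then
$$v(c_n)+\sum_{\beta\neq\alpha}n_\beta v(b_\beta)=\Big(1-\frac{\eta}{s}\Big)v(c_n)+\sum_{\beta\neq\alpha}\frac{v(b_\beta)}{s}\big(v(c_n)+sn_\beta\big)\geq-\frac{C\eta}{s}.$$
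Thus the specialization of $f$ at $b$ lies in $\Rbd$, with valuation at least $-C\eta/s$.

Choose generators $e_j$ of $M_0$. The $\varphi_\alpha(e_j)$ are combinations of the $e_j$ over $\OO_\Delta^\dagger$, and conversely. After specialization at $b$, the $e_j$ span an $\Rint$-lattice in an $\Rbd$-form of $(M_b)_\R$. In a basis of this lattice, the Frobenius matrix $\Phi$ satisfies $w(\Phi^{\pm1})\geq-C'\eta$, with $C'$ independent of $b$. Hence $|\deg M_b|\leq C'\eta\rk M$. Let $N\subset M_b$ be a subbundle of rank $n$. A generator $u$ of $\bigwedge^nN_\R$ satisfies $(\bigwedge^n\Phi)\varphi_\alpha(u)=\lambda u$, where $-w(\lambda)=\deg N$. Lemma \ref{lemmcontract} gives $w(\lambda^{-1}\bigwedge^n\Phi)\leq0$, so that $\deg N\leq nC'\eta$. Letting $\eta\to0$, we see that $M_b$ is semistable of degree $0$, hence \'etale.
\end{proof}

\begin{rema}\label{remaexample}
(1) After enlarging $E$, there are line bundles with arbitrary rational partial degrees, and twisting does not change the numbers $\deg_\alpha\deg_\beta-\rk\cdot\ch_{\alpha\beta}$. So the semistable bundles for which all the inequalities in the first assertion of theorem \ref{theoBogomolov} are equalities are exactly the twists of \'etale bundles.

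\noindent
(2) The condition on $\ch_2$ cannot be omitted. Take $\Delta=\{1,2\}$, with the same lift in both variables, and two distinct orbits $o,o'$ of the same degree $d$, for instance two Galois conjugate ones. Choose distinct lines $\ell_1,\ldots,\ell_4\subset E^2$. Let $M\subset\OO^2$ be the sheaf of sections with values in $\ell_1,\ldots,\ell_4$ along the walls $\{x_1\in o\}$, $\{x_1\in o'\}$, $\{x_2\in o\}$, $\{x_2\in o'\}$ respectively. It is reflexive on a surface, hence a bundle. Its general axes in both directions are sums of two line bundles of degree $-d$, so $M$ is semistable for every polarization. But an axis contained in $\{x_2\in o\}$ has a quotient of rank $1$ and degree $-2d$, namely its image in $\ell_3\otimes\OO$. So no twist of $M$ is \'etale.
\end{rema}

\subsection{Application to $p$-adic representations of products of Galois groups}

Assume that $q_\alpha=\#k$ for all $\alpha$, and let $G$ be the absolute Galois group of $k(\!(x)\!)$. By Fontaine's equivalence \cite{Fo}, an \'etale $\varphi_\alpha$-module over $\R$ defines a continuous $E$-linear representation of $G$. This functor is exact and fully faithful, by results of Cherbonnier, Tsuzuki and Kedlaya (\cf \cite[Propositions 1.2.6 and 1.2.7]{K08}). We call the representations in its essential image \emph{$\varphi_\alpha$-overconvergent}.

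\begin{coro}\label{coroGalois}
The following categories are equivalent:
\begin{itemize}
\item[(a)] finite projective $\R_\Delta$-modules with commuting partial Frobenius structures that are semistable, with $\deg=0$ and $\ch_2=0$;
\item[(b)] continuous finite-dimensional $E$-linear representations of $G^\Delta$ whose restriction to the factor of index $\alpha$ is $\varphi_\alpha$-overconvergent for every $\alpha$.
\end{itemize}
\end{coro}

\begin{proof}
We use lemma \ref{lemmDeligne} to identify both with the tensor product of the categories of \'etale $\varphi_\alpha$-modules over $\R$. For (a), the assumptions of the lemma follow from theorem \ref{theoslope} and its proof, and from proposition \ref{propKunneth} by letting $r\to0$.

For (b), the category is abelian and the formula for morphisms is clear. Let $V$ be an object, and $C\subset\End_E(V)$ the commutant of the factors of index different from $\alpha$. The factor of index $\alpha$ acts on $C$ by left multiplication. As a representation of this factor, $C$ is the kernel of a morphism between finite sums of copies of $V$, so it is $\varphi_\alpha$-overconvergent. The evaluation map $C\boxtimes V|_{G^{\Delta\setminus\{\alpha\}}}\to V$ is equivariant and surjective. By induction on $\delta$, the representation $V$ is a quotient of an external product of overconvergent representations.
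\end{proof}

\begin{thebibliography}{99}

\bibitem{Be}
L.~Berger.
\newblock Repr\'esentations $p$-adiques et \'equations diff\'erentielles.
\newblock {\em Invent. Math.}, 148:219--284, 2002.

\bibitem{Bo}
F.~Bogomolov.
\newblock Holomorphic tensors and vector bundles on projective varieties.
\newblock {\em Math. USSR Izv.}, 13:499--555, 1979.

\bibitem{BCM}
O.~Brinon, B.~Chiarellotto, and N.~Mazzari.
\newblock Multivariable de Rham representations, Sen theory and $p$-adic differential equations.
\newblock arXiv preprint, 2021.

\bibitem{CKZ}
A.~Carter, K.~Kedlaya, and G.~Z\'abr\'adi.
\newblock Drinfeld's lemma for perfectoid spaces and overconvergence of multivariate $(\varphi,\Gamma)$-modules.
\newblock {\em Doc. Math.}, 26:1329--1393, 2021.

\bibitem{De}
P.~Deligne.
\newblock Cat\'egories tannakiennes.
\newblock In {\em The Grothendieck Festschrift, Vol. II}, pages 111--195. Birkh\"auser, 1990.

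\bibitem{Do}
S.~Donaldson.
\newblock Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles.
\newblock {\em Proc. London Math. Soc.}, 50:1--26, 1985.

\bibitem{Dr}
V.~Drinfeld.
\newblock Langlands' conjecture for $\mathrm{GL}(2)$ over functional fields.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Helsinki, 1978)}, pages 565--574, 1980.

\bibitem{Fo}
J.-M. Fontaine.
\newblock Repr\'esentations $p$-adiques des corps locaux. I.
\newblock In {\em The Grothendieck Festschrift, Vol. II}, pages 249--309. Birkh\"auser, 1990.

\bibitem{EGA}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie.
\newblock {\em Publ. Math. IH\'ES}, 17, 1963.

\bibitem{GH}
M.~Hopkins and B.~Gross.
\newblock The rigid analytic period mapping, Lubin--Tate space, and stable homotopy theory.
\newblock {\em Bull. Amer. Math. Soc.}, 30:76--86, 1994.

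\bibitem{Ka}
N.~Katz.
\newblock $p$-adic properties of modular schemes and modular forms.
\newblock In {\em Modular functions of one variable III}, volume 350 of {\em Lecture Notes in Math.}, pages 69--190. Springer, 1973.

\bibitem{K04}
K.~Kedlaya.
\newblock A $p$-adic local monodromy theorem.
\newblock {\em Ann. of Math.}, 160:93--184, 2004.

\bibitem{K05}
K.~Kedlaya.
\newblock Slope filtrations revisited.
\newblock {\em Doc. Math.}, 10:447--525, 2005.

\bibitem{K08}
K.~Kedlaya.
\newblock Slope filtrations for relative Frobenius.
\newblock {\em Ast\'erisque}, 319:259--301, 2008.

\bibitem{KDL}
K.~Kedlaya.
\newblock Drinfeld's lemma for $F$-isocrystals, I.
\newblock arXiv:2210.14866.

\bibitem{Kmon}
K.~Kedlaya.
\newblock Monodromy representations of $p$-adic differential equations in families.
\newblock arXiv:2209.00593.

\bibitem{KL}
K.~Kedlaya and R.~Liu.
\newblock Finiteness of cohomology of local systems on rigid analytic spaces.
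\newblock arXiv:1611.06930.

\bibitem{KX}
K.~Kedlaya and D.~Xu.
\newblock Drinfeld's lemma for $F$-isocrystals, II: Tannakian approach.
\newblock arXiv:2210.14872.

\bibitem{Ki}
R.~Kiehl.
\newblock Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie.
\newblock {\em Invent. Math.}, 2:191--214, 1967.

\bibitem{La}
S.~Langton.
\newblock Valuative criteria for families of vector bundles on algebraic varieties.
\newblock {\em Ann. of Math.}, 101:88--110, 1975.

\bibitem{PZ}
A.~Pal and G.~Z\'abr\'adi.
\newblock Cohomology and overconvergence for representations of powers of Galois groups.
\newblock {\em J. Inst. Math. Jussieu}, 20(2):361--421, 2021.

\bibitem{PV}
L.~Poyeton and P.~Vanni.
\newblock Multivariable $p$-adic Hodge theory for products of Galois groups.
\newblock arXiv:2502.12341.

\bibitem{Qu}
D.~Quillen.
\newblock Higher algebraic $K$-theory: I.
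\newblock In {\em Algebraic $K$-theory I}, volume 341 of {\em Lecture Notes in Math.}, pages 85--147. Springer, 1973.

\bibitem{Si}
C.~Simpson.
\newblock Higgs bundles and local systems.
\newblock {\em Publ. Math. IH\'ES}, 75:5--95, 1992.

\bibitem{UY}
K.~Uhlenbeck and S.-T. Yau.
\newblock On the existence of Hermitian--Yang--Mills connections in stable vector bundles.
\newblock {\em Comm. Pure Appl. Math.}, 39:S257--S293, 1986.

\bibitem{Z}
G.~Z\'abr\'adi.
\newblock Multivariable $(\varphi,\Gamma)$-modules and products of Galois groups.
\newblock {\em Math. Res. Lett.}, 25:687--721, 2018.

\end{thebibliography}

\end{document}
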